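\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{microtype,cite}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{\mathbb T^2}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sS}{\mathsf S}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Grad}{Grad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Finite-time drying for the two-dimensional viscous shallow water system with smooth initial data}
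\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that global regularity fails for the two-dimensional viscous shallow water system with viscous term $\dv(\rho\nabla u)$, on the torus $\T$ and in the plane $\R^2$. For every pressure $\rho^\gamma$, $\gamma\ge1$, there are $C^\infty$ initial data with strictly positive density whose solution forms a vacuum at one point in finite time. There is no external force, and the density and velocity remain bounded. The singularity is described by a smooth, non-radial self-similar solution of the system without inertia and pressure. This profile is a rapidly rotating vortex carrying a weak spiral wave, whose mean effect steepens the density. Its far field contains three growing modes. We choose the parameters so that the corresponding time exponents are integers, which allows a smooth ambient flow to drive the singularity. Inertia and pressure are then restored by a finite-dimensional degree argument.
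\end{abstract}

\section{Introduction}\label{sec:intro}

In a thin layer of viscous fluid the depth-integrated viscosity is proportional to the depth, so a shallow spot offers little resistance to further stretching. The question is whether a smooth flow of positive depth can run dry in finite time, with no force acting on it and no boundary to pull against. For the two-dimensional viscous shallow water system, Theorem~\ref{thm:main} shows that it can.

Let $\Omega$ be $\T=\R^2/\mathbb Z^2$ or $\R^2$. The density, or depth, $\rho$ and the velocity $u$ solve
\begin{align}
 \rho_t+\dv(\rho u)&=0,\label{eq:mass}\\
 \rho(u_t+u\cdot\nabla u)+\nabla\rho^\gamma&=\dv(\rho\nabla u),\label{eq:momentum}
\end{align}
where $\gamma\ge1$ and $(\dv(\rho\nabla u))_i=\partial_j(\rho\partial_ju_i)$. In the plane, $(\rho,u)\to(1,0)$ at infinity. The case $\gamma=2$ is the viscous shallow water, or viscous Saint-Venant, system in the form studied in \cite{Sundbye,WangXu,BD}.

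For this system and its variants, classical solutions exist locally in time, and globally for small perturbations of a constant state \cite{Bui,Kloeden,Sundbye,WangXu,CMZ}. The Bresch--Desjardins entropy \cite{BD} leads to global weak solutions for large data \cite{LiXin,VY}, but these may contain vacuum. Whether large smooth solutions stay positive in two dimensions has remained open.

Under symmetry assumptions they do. This is known in one dimension \cite{Haspot,CDNP}, and Chen, Zhang and Zhu \cite{CZZ} and Huang, Meng and Zhang \cite{HMZradial} obtained global regular solutions for large radial data. Huang, Lei and Meng \cite{HLM} extended this to rotationally symmetric flows with swirl in a disk, for $\gamma>1$ and for both the stress in \eqref{eq:momentum} and the symmetric stress. Without symmetry, Bresch, Zhang and Zhu \cite{BZZ} constructed global expanding solutions of large mass for the symmetric stress.

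Capillarity removes the need for symmetry. Consider
\begin{equation}\label{eq:effective}
 \rho_t+\dv(\rho v)=\mu\Delta\rho,\qquad
 \rho\bigl(v_t+(v-\mu\nabla\log\rho)\cdot\nabla v\bigr)+\nabla\rho^\gamma=\dv(\rho\nabla v).
\end{equation}
For $\mu=1$ this is the quantum Navier--Stokes system with matched coefficients, written in the effective velocity. It has global positive strong solutions for arbitrary large data in two dimensions \cite{HMZ,HGL}. Huang and Zhou \cite{HZ} proved the same in three dimensions for $1\le\gamma\le3$, with a Poisson force. For $\mu=0$, \eqref{eq:effective} is \eqref{eq:mass}--\eqref{eq:momentum}.

Singularities from smooth positive data are known for other viscosity laws in three dimensions. Implosions were constructed for constant viscosity \cite{MRRS} and for viscosity given by a small power of the density \cite{CLZ}. For radial flows, Huang and Li \cite{HL} found vacuum formation at a wall when the viscosity is $\rho^\alpha$ with $\alpha>1$. Li and Wu \cite{LiWu} found cavitation at the center when the ratio of the two viscosity coefficients exceeds a threshold. The singularity below concerns the two-dimensional shallow water law, for which the symmetric theory gives global regularity.

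We write $A\asymp B$ for two-sided bounds by positive multiples. The letter $C$ denotes a positive constant that may change from line to line.

\begin{definition}[Smooth positive solution]\label{def:solution}
A smooth positive solution on a time interval $J$ is a solution of \eqref{eq:mass}--\eqref{eq:momentum} with $(\log\rho,u)\in C(J;H^j(\Omega))$ for every $j$.
\end{definition}

We use the standard local theory for hyperbolic--parabolic systems \cite{VH}. Smooth positive solutions exist locally, are unique, depend continuously on their data, and continue with bounds in every $H^j$ as long as $(\log\rho,u)$ is bounded in $H^4$.

\begin{theorem}\label{thm:main}
Let $\gamma\ge1$ and $\Omega=\T$ or $\R^2$. There are data with
\[
 (\rho_0-1,u_0)\in C_c^\infty(\Omega),\qquad \inf\rho_0>0,
\]
whose smooth positive solution has a finite lifespan $T$. The functions $\rho$ and $u$ are bounded on $\Omega\times[0,T)$. There are $c,\sigma>0$ such that
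\begin{equation}\label{eq:rates}
 \rho(x,t)\asymp\min\bigl\{1,\ |x|+(T-t)^c\bigr\}^\sigma,\qquad
 \|\nabla u(t)\|_\infty\asymp(T-t)^{-1}\qquad(t\uparrow T).
\end{equation}
More precisely, for some $\delta>0$, as $(x,t)\to(0,T)$,
\begin{equation}\label{eq:asymptotic}
 \rho(x,t)=(T-t)^{c\sigma}H\Bigl(\frac{x}{(T-t)^c}\Bigr)
 \Bigl(1+O\bigl((|x|+(T-t)^c)^\delta\bigr)\Bigr),
\end{equation}
where $H$ is the profile of Theorem~\ref{thm:profile}.
\end{theorem}

Adding a dummy variable gives the same breakdown on $\mathbb T^3$. Thus the mass diffusion in \eqref{eq:effective} cannot be dropped from the large-data theory. We make no claim that the singularity is stable. The proof uses the gradient form of the stress, and it does not cover the symmetric stress.

Near the singular point, inertia and pressure are of lower order. The self-similar solutions of the remaining system satisfy
\begin{equation}\label{eq:profile}
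 \dv\bigl(H(y+U)\bigr)=(\sigma+2)H,\qquad \dv(H\nabla U)=0\qquad(y\in\R^2).
\end{equation}

\begin{theorem}\label{thm:profile}
There are $\sigma\ge10$, $c\ge10$ and a smooth solution $(H,U)$ of \eqref{eq:profile} with $H>0$ and the following properties.
\begin{enumerate}
\item[(i)] $U(0)=0$, $\nabla H(0)=0$ and $\nabla U(0)+\nabla U(0)^{\mathsf T}=\sigma I$. Every orbit of $y+U$ other than the origin runs from the origin to infinity.
\item[(ii)] As $|y|\to\infty$, with smooth functions $\phi_n,U_n$ of the polar angle and integers $n$,
\begin{equation}\label{eq:expansion}
\begin{aligned}
 \log H&=\sigma\log|y|+\sum_{0\le n<4c}|y|^{-n/c}\phi_n+O(|y|^{-4}),\\
 U&=\sum_{1\le n<4c}|y|^{1-n/c}U_n+O(|y|^{-3}).
\end{aligned}
\end{equation}
These expansions may be differentiated any number of times.
\end{enumerate}
\end{theorem}

The first difficulty is smoothness at the origin. In a radial flow without inertia and pressure, $\partial_r\log\rho$ is constant along particle paths, and a radial profile with growing density is only H\"older continuous. We therefore add a rotation of size $\eps^{-2}$ and a spiral wave that displaces the particles by $O(\eps)$. The wave exerts a mean radial force of order one. Lemma~\ref{lem:drift} identifies this force as a positive multiple of a Wronskian, so it has one sign, and the averaged equations have a smooth global solution (Proposition~\ref{prop:averaged}). The calculation is one of Lagrangian-mean type, in the spirit of \cite{AM}. The idea of letting non-axisymmetric waves supply the stress that a collapsing vortex lacks also appears in the construction \cite{OpenAI} for the forced incompressible equations.

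The limit $\eps\to0$ is singular, and the rotation is fast only up to a large radius $R$. In Section~\ref{sec:exact} we work with functions holomorphic in the radius, for which the inverse of the fast transport operator gains one angular derivative uniformly in $\eps$. The transition region $|y|\asymp R$ is handled by an explicit Mellin transform.

The second difficulty is that the profile must be driven from outside. At scale $(T-t)^c$, a far-field mode $|y|^\nu$ of $U$ corresponds to an ambient velocity proportional to $(T-t)^{c(1-\nu)-1}$. The ambient flow is smooth at time $T$, so $c(1-\nu)$ should be an integer. Our profiles have three growing modes, whose exponents depend on the angular shape of the density at infinity. In Section~\ref{sec:far} we show that varying $\sigma$ and $\eps$ makes the three numbers $1-\nu$ commensurable. This gives \eqref{eq:expansion}.

After this choice the self-similar solution has many time derivatives up to $t=T$ away from the origin, and inertia is a small perturbation in norms that include them. As in \cite{MRRS}, high spatial derivatives are damped and finitely many directions remain to be controlled. Sections~\ref{sec:linear} and~\ref{sec:main-proof} do this by compactness and degree theory, without computing a spectrum.

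\section{Lagrangian formulation and the averaged profile}\label{sec:averaged}

In Sections~\ref{sec:averaged}--\ref{sec:far}, $k$ is a large fixed integer and $\sigma\in[\frac52k^2,\frac52k^2+1]$. Let $\nu_l$ be the positive root of $\nu^2+\sigma\nu=l^2$, and put $\beta=1-\nu_1$. Then
\begin{equation}\label{eq:nu}
 \nu_1=O(k^{-2}),\qquad \nu_{k\pm1}=\tfrac25\bigl(1\pm\tfrac2k\bigr)+O(k^{-2}),\qquad
 \nu_l>1.59\quad(|l|\ge2k-1).
\end{equation}
Constants in error terms expressed through powers of $k$, or of a wave number $m$, are absolute. Other constants may depend on $k$ and are uniform in $\sigma$.

\subsection{The ansatz}
We use polar coordinates $r=e^\xi$, $\theta$. A dot denotes $\partial_\xi$, and $\langle\cdot\rangle$ is the mean in $\theta$. Vectors are written in the frame $(e_r,e_\theta)$, in which their angular derivative is
\[
 \nabla_\theta a=(\partial_\theta a^r-a^\theta,\ \partial_\theta a^\theta+a^r).
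\]
A field of \emph{mode} $m$ has components proportional to $e^{im\theta}$. It splits into two parts on which $\nabla_\theta=il$, $l=m\pm1$. We call it \emph{regular} if these parts are $r^{|l|}$ times convergent power series in $r^2$, that is, if it is analytic at the origin in Cartesian coordinates. A general field is regular if all its modes are.

The unknowns are a mean velocity $V(\xi)$ and a displacement $z(\xi,\theta)$, which is $2\pi/k$-periodic with $\langle z\rangle=0$. We require $V$ and $rz$ to be regular, and $V=\frac\sigma2re_r+O(r^{2k-3})$. Define $w,s,H_0,f,\nu$ and the operators $L_l$ by
\begin{equation}\label{eq:mean-def}
\begin{gathered}
 w=r+V^r,\qquad \dot w+(1+s)w=(\sigma+2)r,\qquad \dot H_0=sH_0,\\
 L_l=\partial_\xi^2+s\partial_\xi-l^2,\qquad L_1f=0,\qquad \nu=\dot f/f,
\end{gathered}
\end{equation}
with $H_0\to1$ and $f/r\to1$ as $r\to0$. Thus $\dot\nu=1-s\nu-\nu^2$, and $0<\nu\le1$ if $s\ge0$. The vector field $\mathcal T=we_r+(\eps^{-2}f+V^\theta)e_\theta$ satisfies $\dv(H_0\mathcal T)=(\sigma+2)H_0$. Set
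\begin{equation}\label{eq:ansatz}
 Y=r(e_r+\eps z),\qquad H\circ Y=H_0/\det\nabla Y,\qquad U\circ Y=\mathcal T\cdot\nabla Y-Y.
\end{equation}
If $Y$ is a diffeomorphism, it carries $\mathcal T$ to $y+U$ and the measure $H_0\dd y$ to $H\dd y$. Hence the first equation of \eqref{eq:profile} holds. Explicitly,
\begin{equation}\label{eq:v}
 U\circ Y=\eps^{-2}fe_\theta+\eps^{-1}v+V,\qquad
 v=f\nabla_\theta z+\eps^2(w\dot z+V^rz+V^\theta\nabla_\theta z).
\end{equation}

Write matrices by columns, and put
\[
 \Grad a=(\dot a\,|\,\nabla_\theta a),\qquad
 \Div(a_1|a_2)=\dot a_1+sa_1+\nabla_\theta a_2,\qquad M=(\dot z+z\,|\,\nabla_\theta z).
\]
Then $\nabla Y=I+\eps M$. With $G=(I+\eps M)^{-1}(I+\eps M)^{-\mathsf T}$, the change of variables gives
\begin{equation}\label{eq:residual}
 r^2\bigl(H^{-1}\dv(H\nabla U)\bigr)\circ Y=\Div\bigl(\Grad(U\circ Y)\,G\bigr)
 =\eps^{-1}\mathcal Lz+L_1V+\mathcal N,
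\end{equation}
where
\begin{align}
 \mathcal Lz&=\Div\bigl(\Grad v-\Grad(fe_\theta)(M+M^{\mathsf T})\bigr),\label{eq:L}\\
 \mathcal N&=\Div\Bigl(\eps^{-2}\Grad(fe_\theta)\bigl(G-I+\eps(M+M^{\mathsf T})\bigr)
   +\Grad(\eps^{-1}v+V)(G-I)\Bigr).\label{eq:N}
\end{align}
The mean $\langle\mathcal N\rangle$ at $\eps=0$ is a quadratic expression $\mathcal Q$ in $(z,v)$. The \emph{averaged system} is
\begin{equation}\label{eq:averaged}
 \mathcal Lz=0\quad\text{with }\eps=0,\qquad L_1V+\mathcal Q=0.
\end{equation}

\subsection{Linear waves and their mean force}
The Eulerian first variations of $\log H$ and $\eps^2U$ are
\begin{equation}\label{eq:eulerian}
 \varphi=-\dot z^r-(2+s)z^r-\partial_\theta z^\theta,\qquad \tilde v=v-\Grad(fe_\theta)z.
\end{equation}
For mode $m$ write $\varphi=\Phi e^{im\theta}$ and $\tilde v=(iA,B)e^{im\theta}$. We shall also need the \emph{conical case} $V=0$, $s=\sigma$, $f=r^{\nu_1}$, which describes large radii. If $\eps=0$, or in the conical case, $\mathcal Lz=0$ is the linearization of \eqref{eq:profile} and reads
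\begin{equation}\label{eq:waves}
\begin{gathered}
 (L_1-m^2)A=2mB+mf\Phi,\qquad (L_1-m^2)B=2mA-\dot f\dot\Phi,\\
 i\eps^2r\dot\Phi=mf\Phi+\dot A+(1+s)A+mB.
\end{gathered}
\end{equation}
For $\eps=0$ put $K=\dot A+A$, $\Theta=\dot B+\nu f\Phi+A/m$ and $\tilde B=B+\nu A/m$. Then $f\Phi=-B-(K+sA)/m$, and \eqref{eq:waves} becomes the real system
\begin{equation}\label{eq:first-order}
\begin{aligned}
 \dot A&=K-A,& \dot K+sK&=(m^2-\nu)A+m\tilde B,\\
 \dot{\tilde B}&=\Theta+\nu\tilde B+\tfrac{2\nu}mK-\tfrac{2\nu^2+\nu}mA,\quad&
 \dot\Theta+s\Theta&=m^2\tilde B+\bigl((2-\nu)m-\tfrac1m\bigr)A.
\end{aligned}
\end{equation}
Write $X=(A,\tilde B)$ and $Z=(K,\Theta)$. By \eqref{eq:eulerian}, $Xe^{im\theta}=f(mz^r,z^r+imz^\theta)$. Thus $X$ determines $z$, and $|X|\asymp f|z|$ for fixed $m$.

\begin{lemma}\label{lem:riccati}
Let $\eps=0$ and $m\ge k$. Suppose that $s\ge0$ comes from a regular $V$, or that we are in the conical case. Let $p\in(0,m]$ solve $\dot p=m^2-sp-p^2$, with $p(-\infty)=m$ or $p=\nu_m$ respectively. Then \eqref{eq:first-order} has an invariant plane $Z=\sS X$ with $\sS=p(I+O(1/m))$, on which
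\begin{equation}\label{eq:plane}
 \dot X=\bigl(\operatorname{diag}(p-1,p+\nu)+O((1+p)/m)\bigr)X.
\end{equation}
In the first case this plane consists exactly of the solutions with $rz$ regular. In the conical case, two of the four exponents of \eqref{eq:first-order} have real part at most $-\sigma$. The other two are $-0.6+O(1/k)$ and $0.4+O(1/k)$ if $m=k$, and have real part at least $0.58$ if $m\ge2k$.
\end{lemma}
\begin{proof}
With $\sS=p(I+\mathsf E)$ and $|\mathsf E|\le1$, the Riccati equation for $\sS$ is
\[
 p\dot{\mathsf E}+(m^2+p^2)\mathsf E+p^2\mathsf E^2=O(m).
\]
A ball $|\mathsf E|\le C/m$ is forward invariant, and the flow contracts it at rate at least $m$. Starting from $\xi=-\infty$ gives $\sS$, and \eqref{eq:plane} follows. The vector $Z'=Z-\sS X$ solves $\dot Z'=-(s+p(I+O(1/m)))Z'$. Together with \eqref{eq:nu}, this proves the assertions about the conical case. It also shows that every solution tending to zero at $-\infty$ lies in the plane.

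For $s=0$ and $\nu=1$, a solution proportional to $r^\lambda$ satisfies
\[
 (\lambda^2+\lambda-m^2)A=mB,\qquad m(\lambda^2-\lambda-m^2)B=(2m^2+\lambda^2-1)A.
\]
So $\lambda=\pm(m\pm1)$, and $B=-A$ when $\lambda=m-1$. In the first case the coefficients differ from these values by even power series that are $O(r^4)$. The Frobenius series with exponents $m\pm1$ therefore contain no logarithms. They are regular, because $B=-A$ says that the term of order $r^{m-1}$ belongs to $l=m-1$.
\end{proof}

Now let $z$ be the sum of a regular solution of mode $k$ and its complex conjugate. For two amplitudes put $[a,b]=2\Im(a\bar b)$. This is the mean of the product of the real functions with amplitudes $a$ and $ib$.

\begin{lemma}\label{lem:drift}
The radial component of $\mathcal Q$ is
\begin{equation}\label{eq:drift}
 \mathcal Q^r=\Lambda\,\frac{[B,A]}f,\qquad
 \Lambda=k^2-1+\det\sS-\nu\sS_{22}+\frac\nu k\sS_{12}=k^2+p^2+O(k).
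\end{equation}
\end{lemma}
\begin{proof}
Insert this $\eps$-independent $z$ in \eqref{eq:ansatz} and expand at a fixed Eulerian point:
\[
 \log H=\log H_0+\eps\varphi+\eps^2\varphi_2+\cdots,\qquad
 U=\eps^{-2}fe_\theta+\eps^{-1}\tilde v+U_0+\cdots.
\]
The residual \eqref{eq:residual} is bounded as $\eps\to0$, so its limit may be computed in these variables. In the continuity equation and in the radial residual, $\varphi_2$ occurs only through $f\partial_\theta\varphi_2$, which has mean zero. With $\bar U=\langle U_0^r\rangle$, the means of the terms of order one give
\begin{align*}
 \dot{\bar U}+(1+s)\bar U+[\dot\Phi,A]+k[B,\Phi]&=(\sigma-s)r,\\
 L_1\bar U+[\dot\Phi,\dot A]+k[\Phi,kA+B]&=L_1V^r+\mathcal Q^r.
\end{align*}
By \eqref{eq:waves}, $k[B,\Phi]=[\Phi,\dot A]+(1+s)[\Phi,A]$. Hence $\bar U+[\Phi,A]$ solves the same first-order equation as $V^r$. Both vanish at the origin, so they are equal. Using the equation for $A$ in \eqref{eq:waves}, we obtain
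\[
 \mathcal Q^r=-(\partial_\xi+s)[\dot\Phi,A]-k[\Phi,B].
\]
Modulo real multiples of $A$, we have $f\dot\Phi\equiv-\Theta-B$ and $\dot B\equiv\Theta+\nu B+\nu K/k$. Therefore
\begin{align*}
 f\mathcal Q^r&=(\partial_\xi+s-\nu)[\Theta+B,A]+[K+sA,B],\\
 (\partial_\xi+s)[\Theta,A]&=k^2[B,A]+[\Theta,K]-[\Theta,A],\\
 \partial_\xi[B,A]&=[\Theta,A]+(\nu-1)[B,A]+\tfrac\nu k[K,A]+[B,K].
\end{align*}
Thus $f\mathcal Q^r=(k^2-1)[B,A]+[\Theta,K]-\nu[\Theta,A]+\frac\nu k[K,A]$. Substituting $Z=\sS X$ gives \eqref{eq:drift}.
\end{proof}

\subsection{Solution of the averaged system}
Put $\omega=w/r$ and $D=[B,A]/(rf)$. From \eqref{eq:mean-def} we get $L_1V^r=s(w-r)-w\dot s$. The radial equation in \eqref{eq:averaged} and Liouville's formula for the Wronskian $[B,A]=[\tilde B,A]$ give
\begin{equation}\label{eq:ode}
\begin{gathered}
 \dot\omega=\sigma+2-(2+s)\omega,\qquad \omega\dot s=s(\omega-1)+\Lambda D,\\
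 \dot D=\bigl(-2+\operatorname{tr}\sS+\tfrac{2\nu}k\sS_{12}\bigr)D=\bigl(-2+2p(1+O(1/k))\bigr)D.
\end{gathered}
\end{equation}
With the Riccati equations for $\nu$ and $\sS$, this is an analytic autonomous system.

\begin{proposition}\label{prop:averaged}
The averaged system has a global regular solution $(V_*,z_*)$, continuous in $\sigma$, with $z_*$ of modes $\pm k$, with $\omega,s,D>0$, and with $p(0)\ge k/2$. As $\xi\to\infty$, $(\omega,s,\nu,\sS,D)$ converges exponentially to an equilibrium at which $(\omega,s,\nu,D)=(1,\sigma,\nu_1,0)$ and all eigenvalues have real part at most $-\beta$. For large $r$,
\begin{equation}\label{eq:averaged-growth}
 C^{-1}r^{0.39}\le|z_{*,k}|\le Cr^{0.41},\qquad |V_*|\le Cr^{0.83},
\end{equation}
where $z_{*,k}$ is the mode $k$ of $z_*$.
\end{proposition}
\begin{proof}
At the equilibrium with $(\omega,s,\nu,D)=(1+\sigma/2,0,1,0)$ the linearization is block triangular. The eigenvalue belonging to $D$ is $2k-2$, since the regular exponents are $k\pm1$. All other eigenvalues have real part less than one. There is therefore a solution given by a convergent power series in $r^{2k-2}$, with $D>0$ and $s>0$. These signs, and that of $\omega$, persist. We translate $\xi$ so that $p(0)\ge k/2$.

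Put $\mu=(\sigma+2)/\omega$. Then
\[
 \dot\mu=\mu(2+s-\mu),\qquad \dot s=s+\frac{\mu(\Lambda D-s)}{\sigma+2}.
\]
We have $2\le\mu\le2(s+2)$, because at the upper bound $\dot\mu/\mu=-\mu/2$ while $\dot s/(s+2)\ge-\mu/(\sigma+2)$. Since $D$ grows at most exponentially, the solution is global. The function $J=s\mu^{-1/(\sigma+2)}$ satisfies
\[
 (\sigma+2)\dot J/J=\sigma-s+\mu\Lambda D/s,\qquad s(2s+4)^{-1/(\sigma+2)}\le J\le s.
\]
If $J\le0.9\sigma$, then $s\le0.95\sigma$, and $J$ increases at a fixed exponential rate. Hence $s\ge J\ge0.9\sigma$ for large $\xi$. It follows that $\limsup p\le4/9$ and $D=O(e^{-\xi})$, and then that $J$, $s$ and $\mu$ are bounded. Finally,
\[
 \frac d{d\xi}\Bigl(\frac\mu{\sigma+2}-\log\mu+s-\sigma\log s\Bigr)
 =-\frac{(\mu-\sigma-2)^2}{\sigma+2}+O(D).
\]
All derivatives are bounded, so $\mu\to\sigma+2$, $\dot\mu\to0$ and $s\to\sigma$. The Riccati variables converge as well. At the limit, the eigenvalues of the $(\omega,s)$ block are $-\beta$ and $-\sigma-1-\nu_1$. The eigenvalue of $D$ is $-1.2+O(1/k)$, and the remaining ones have real part at most $-k$.

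Define $z_*$ by $X(0)=(1,\frac i2f(0)D(0))$, so that $[B,A]=rfD$. The real and imaginary parts of $X$ span the solutions of \eqref{eq:plane}, whose largest exponent at infinity is $0.4+O(1/k)$. This gives the bounds on $z_*$. Since $\mathcal Q^\theta=O(f|z_{*,k}|^2)$, integrating $L_1V^\theta=-\mathcal Q^\theta$ from the origin gives a regular $V_*^\theta$ that is $O(r^{2k-3})$ at zero and $O(r^{0.83})$ at infinity.
\end{proof}

\section{Exact self-similar profiles}\label{sec:exact}

\subsection{Holomorphic spaces and the transport operator}
A star marks the coefficients belonging to $V_*$. They are holomorphic in $r$ near zero, and in $\xi$ on a horizontal strip, where they retain their asymptotics. Put
\[
 \zeta(\xi)=\int_\xi^\infty\frac{f_*}{w_*}\dd\xi'.
\]
This function is asymptotically linear at $-\infty$ and asymptotic to a multiple of $e^{-\beta\xi}$ at $+\infty$. For small $\vartheta>0$, its inverse extends holomorphically to the sector $|\arg\zeta|<\vartheta$. Let $\mathcal D$ be the image of this sector. It is asymptotic to a strip at $+\infty$, and near $-\infty$ it covers a full punctured disk in the variable $r$. We take $\vartheta$ so small that $|\mathrm d\xi|\le2|\mathrm d\Re\xi|$ on the curves $\arg\zeta=\text{const}$.

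Set $R=\eps^{-2/\beta}$ and $\varsigma=\eps^{-2}|\zeta|$, so that $\varsigma\asymp1$ when $|r|\asymp R$. Fix
\[
 b=0.42,\qquad b'=0.38 .
\]
For $a\in\{b,b'\}$ define the weights
\begin{gather*}
 \varpi=\min\{|r|^{k-2},|r|^a,R^a\},\qquad \varpi_1=|f_*|\,\varpi\max\{1,|r|/R\}^{2b},\\
 \varpi_2=|f_*|\min\{|r|^{2k-4},|r|^{2b}\}.
\end{gather*}
Unless stated otherwise, $a=b$. Then $\varpi\varpi_1=\varpi_2$, which is independent of $\eps$. Note also that $\eps R^{2b-b'}\to0$ as $\eps\to0$. With $\eta=1+\min\{1,\varsigma\}^{1/10}$ and $F=\sum_{m\in k\mathbb Z}F_m(\xi)e^{im\theta}$ holomorphic on $\mathcal D$, put
\[
 \|F\|_{j,\varpi}=\sum_m\sup_{\mathcal D}\frac{e^{\eta|m|}}\varpi\sum_{i\le j}(1+|m|)^{j-i}|\partial_\xi^iF_m|.
\]
These norms are submultiplicative up to a constant, with the weights multiplying. Let $T_*=\eps^2w_*\partial_\xi+f_*\nabla_\theta$. Constants in this section are independent of small $\eps$.

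\begin{lemma}\label{lem:transport}
Let $F$ have mode $m\ne0$ and $\|F\|_{j,\varpi_1}<\infty$, where $0\le j\le2$. The equation $T_*z=F$ has a unique solution with $\|z\|_{0,\varpi}<\infty$, and
\begin{equation}\label{eq:transport}
 |m|\,\|z\|_{j,\varpi}\le C\|F\|_{j,\varpi_1}.
\end{equation}
If $F$ is regular, so is $rz$. The estimate also holds with all norms restricted to $\{\varsigma\ge1\}$, and with $\partial_\theta$ in place of $\nabla_\theta$.
\end{lemma}
\begin{proof}
On a component with $\nabla_\theta=il$, the equation is $-\eps^2z_\zeta+ilz=F/f_*$. Its homogeneous solution has constant modulus on the real axis, which gives uniqueness. For $l>0$ take
\[
 z(\zeta)=e^{-i\vartheta}\int_0^\infty\exp(-ile^{-i\vartheta}x)\,(F/f_*)(\zeta+\eps^2xe^{-i\vartheta})\dd x,
\]
and for $l<0$ use the conjugate direction. Along the ray, $\varsigma$ increases at a rate comparable to one, $\eta$ is nondecreasing, and $\varpi$ is at most a constant times its initial value. Since $2b/\beta<9/10$, we have $\varpi_1/|f_*|\le C\varpi(1+\mathrm d\eta/\mathrm dx)$. The case $j=0$ now follows from
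\[
 \int_0^\infty e^{-|l|x\sin\vartheta-|m|(\eta(x)-\eta(0))}\Bigl(1+\frac{\mathrm d\eta}{\mathrm dx}\Bigr)\dd x\le\frac C{|m|}.
\]
On $\{\varsigma\ge1\}$, differentiate the integral in $\zeta$. Here $\partial_\xi=-(f_*/w_*)\partial_\zeta$ and $|f_*/w_*|\asymp\min\{1,|\zeta|\}$, which is nondecreasing along the ray. On $\{\varsigma\le1\}$, use the equation and $|f_*|\varpi\le\varpi_1\le C\eps^2|w_*|\varpi$. This proves \eqref{eq:transport}. Finally, the equation for $rz$ has a regular singular point at $r=0$ with nonreal exponent, so it has a regular power series solution.
\end{proof}

Let $\mathcal X$ be the space of $z$ with $\langle z\rangle=0$, $rz$ regular and $\|z\|_{0,\varpi}<\infty$, normed by $\|z\|_{\mathcal X}=\|T_*z\|_{2,\varpi_1}$. Let $\mathcal Y$ be the space of $F$ with $\langle F\rangle=0$ and $F/r^2$ regular, normed by $\|F\|_{0,\varpi_1}$. Let $\mathcal B$ be a small ball, in the norm $\|\cdot\|_{2,\varpi_2}$, of regular complex mean velocities centered at $V_*$.

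\subsection{The linear problem}
We first treat the model equation for $|r|\asymp R$.

\begin{lemma}\label{lem:mellin}
Consider the conical case with $\eps=1$. Let $z$ be a solution of $\mathcal Lz=0$ of mode $m\in\{k,2k,\dots\}$, holomorphic in a horizontal strip, with
\[
 |z|\le C\min\{1,|r|^a\},\qquad |v/f|\le C\max\{|r|^a,|r|^{2b}\}.
\]
Suppose that $a=b$, or that $a=b'$, $m=k$ and $\Phi(+\infty)=0$. Then $z=0$.
\end{lemma}
\begin{proof}
Put $\Psi=ie^{\beta\xi}\dot\Phi$. In a narrower strip, $\Phi$ obeys the bound on $z$ and, by \eqref{eq:waves}, $\Psi$ obeys the bound on $v/f$. Eliminating $A/f$ and $B/f$ from \eqref{eq:waves} gives
\[
 P(\partial_\xi)\Psi=mQ(\partial_\xi)\Phi,\qquad
 P(\lambda)=\prod_{l=m\pm1}\bigl((\lambda+\nu_1)(\lambda+\nu_1+\sigma)-l^2\bigr).
\]
Here $Q$ is the monic quartic whose roots are the four exponents of Lemma~\ref{lem:riccati}, shifted by $-\nu_1$. The right-hand side is bounded. Hence, at $+\infty$, $\Psi$ is a bounded function plus a combination of the $e^{e\xi}$, where $e$ runs over the roots of $P$ in $(0,2b)$. It follows that
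\[
 h(\lambda)=\int_\R\dot\Phi\,e^{-\lambda\xi}\dd\xi
\]
continues meromorphically to $-\beta<\Re\lambda<a$, with at most simple poles at these points $e-\beta$. Shifting the contour shows that $h$ decays exponentially as $|\Im\lambda|\to\infty$. Moreover $h(0)=\Phi(+\infty)$, and
\begin{equation}\label{eq:recurrence}
 mQ(\lambda)h(\lambda)=i\lambda P(\lambda)h(\lambda-\beta)\qquad(0<\Re\lambda<a).
\end{equation}

Call a root of $P$ \emph{right} if it exceeds $2b$, and a root of $Q$ \emph{right} if its real part exceeds $a$. Put $g_e(\lambda)=1/\Gamma((e-\lambda)/\beta)$ for a right root $e$, and $g_e(\lambda)=\Gamma(1+(\lambda-e)/\beta)$ otherwise. For one choice of sign,
\[
 h_0(\lambda)=\Bigl(\frac\beta me^{\pm i\pi/2}\Bigr)^{\lambda/\beta}\Gamma(1+\lambda/\beta)
 \prod_{P(e)=0}g_e(\lambda)\Big/\prod_{Q(e)=0}g_e(\lambda)
\]
solves \eqref{eq:recurrence}. On the strip $a_1-\beta\le\Re\lambda\le a_1$, $a_1=a-0.005$, the function $h_0$ has no zeros, and it has a pole wherever $h$ does. Thus $h/h_0$ extends to an entire function of period $\beta$.

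Let $n$ be the number of right roots of $Q$ minus that of $P$. By \eqref{eq:nu} and Lemma~\ref{lem:riccati}, $n=0$ if $a=b$, and $n=1$ if $a=b'$. For $y=\Im\lambda$ large, Stirling's formula gives
\[
 |h_0(\lambda)|\ge|y|^{-C}\exp\Bigl(-\frac\pi{2\beta}\bigl((1+2n)|y|\pm y\bigr)\Bigr).
\]
In both cases $h/h_0=o(e^{2\pi|y|/\beta})$, so $h/h_0$ is constant. If $n=0$, it tends to zero in one direction. If $n=1$, it vanishes at $\lambda=0$. Hence $h=0$ and $\Phi=0$.

Now $(A,B)$ is a sum of exponentials with $B=\pm A$. The growth bounds leave only $m=k$ and the exponents $\nu_{k\pm1}$. The last equation of \eqref{eq:waves} excludes these, since $\nu_{k\pm1}+1+\sigma\ne k$. Thus $\tilde v=0$. By \eqref{eq:eulerian} this is a triangular system of homogeneous transport equations for $z^r$ and $z^\theta$, and the decay at $-\infty$ gives $z=0$.
\end{proof}

\begin{proposition}\label{prop:linear}
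If $\mathcal B$ and $\eps$ are small and $V\in\mathcal B$, then $z\mapsto(\mathcal Lz,z_k(0),z_{-k}(0))$ is an isomorphism from $\mathcal X$ onto $\mathcal Y\times\mathbb C^4$ with uniformly bounded inverse. For $z$ of mode $k$, in the norms with $a=b'$,
\begin{equation}\label{eq:lower-weight}
 \|z\|_{\mathcal X}\le C\bigl(\|\mathcal Lz\|_{\mathcal Y}+|z_k(0)|+R^{-b'}|\Phi(+\infty)|\bigr).
\end{equation}
\end{proposition}
\begin{proof}
The function $s-s_*$ and its derivative are $O(\|V-V_*\|\varpi_2/|r|)$, which is integrable in $\xi$. Hence $f/f_*-1$ and $w/w_*-1$ are $O(\|V-V_*\|)$ with two derivatives. Also $\eps^2|V|\varpi\le C\eps^2R^{2b}\varpi_1$. By \eqref{eq:transport}, it therefore suffices to treat the operator \eqref{eq:L} with starred coefficients and $v=T_*z$. It acts on each mode separately, and $\Div\Grad$ acts on the two components of mode $m$ as $L_{m\pm1}$.

\emph{Large modes.} Invert $\partial_\xi^2-l^2$ by integrating its kernel $-e^{-|l|(\xi_>-\xi_<)}/(2|l|)$ along the curves $\arg\zeta=\text{const}$. On these curves $|\mathrm d\eta|\le\frac12|\mathrm d\Re\xi|$, so for large $|l|$ this inverse is uniformly bounded from $\|\cdot\|_{0,\varpi_1}$ to $\|\cdot\|_{2,\varpi_1}$. It produces regular fields. By \eqref{eq:transport}, the other terms of $\mathcal Lz$ have norm at most $C|m|^{-1}\|v\|_{2,\varpi_1}$. A Neumann series thus handles all but finitely many $m$. We now fix $m$, and by conjugation take $m>0$.

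\emph{Index.} The regular solution of $L_l\chi=0$ is positive and increasing on the real axis, so it grows like $r^{\nu_l}$. By variation of constants and \eqref{eq:nu}, $L_l$ is invertible if $m\ge2k$, and is onto with a one-dimensional kernel if $m=k$. For fixed $\eps$, the second term of \eqref{eq:L} is a compact operator on $v$. Indeed, $\ddot z$ is controlled by $v$ and $\dot v$, and $|f_*|\varpi/\varpi_1\to0$ at infinity. The augmented operator therefore has index zero on each mode, and only the uniform estimates remain.

\emph{Second derivatives.} We claim that
\begin{equation}\label{eq:top}
 \|v\|_{2,\varpi_1}\le C(\|\mathcal Lz\|_{\mathcal Y}+\|v\|_{1,\varpi_1}).
\end{equation}
It suffices to bound $f_*\ddot z$. On $\{\varsigma\le1\}$ this follows by differentiating $T_*z=v$. On $\{\varsigma\ge1\}$, up to terms controlled by $\|v\|_{1,\varpi_1}$,
\[
 \mathcal Lz=(\eps^2w_*\partial_\xi+imf_*)\ddot z+(1-2\nu_*)f_*\ddot z^re_\theta .
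\]
Apply Lemma~\ref{lem:transport} first to $\ddot z^r$ and then to $\ddot z^\theta$.

\emph{Compactness.} Suppose that one of the estimates fails along a sequence $\eps_j\to0$, with $\sigma_j$ convergent. Normalize $\|z^j\|_{\mathcal X}=1$, so that the right-hand side tends to zero. By \eqref{eq:top}, there are points $\xi_j$ at which $|v^j|+|\dot v^j|\ge\varpi_1/C$. By the maximum principle for $v^j/r^{k-1}$ and $\dot v^j/r^{k-1}$ on a disk, we may assume that $\Re\xi_j$ is bounded below. By the bound on $\ddot v^j$, we may keep $\xi_j$ a fixed distance from $\partial\mathcal D$. Translate by $\Re\xi_j$ and divide by the weight. A subsequence converges to a nonzero solution of one of four problems.

If $\xi_j$ is bounded, the limit is a regular solution of \eqref{eq:first-order} with $X=O(r^{a+\nu_1})$. For $m=k$ it has $X(0)=0$. For $m\ge2k$, every nonzero solution of \eqref{eq:plane} grows faster than $r^{1/2}$. In both cases the limit vanishes.

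If $1\ll|r_j|\ll R$, the limit solves the conical system \eqref{eq:first-order} with $|X|\le Cr^{a+\nu_1}$ for all $r>0$. It vanishes because no exponent has real part $a+\nu_1$.

If $|r_j|\asymp R$, the limit vanishes by Lemma~\ref{lem:mellin}. The value $\Phi(+\infty)$ passes to the limit because $|\dot z^j|\le C\varpi\varsigma^{1-2b/\beta}$ for $\varsigma\le1$.

If $|r_j|\gg R$, the limit satisfies $\Div\Grad v=0$ with $s=\sigma$ and $|v|\le Cr^{2b+\nu_1}$ for all $r>0$. It vanishes by \eqref{eq:nu}. Each case is a contradiction.
\end{proof}

\subsection{The nonlinear problem}
\begin{proposition}\label{prop:exact}
For small $\eps>0$ there is a smooth solution of \eqref{eq:profile}, invariant under rotation by $2\pi/k$, which satisfies Theorem~\ref{thm:profile}(i) and
\begin{equation}\label{eq:rough-far}
 H=|y|^\sigma g(\theta)\bigl(1+O(|y|^{-1/10})\bigr),\qquad U=O(|y|^{9/10}).
\end{equation}
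These estimates may be differentiated, with constants depending on $\eps$. The positive smooth function $g$ depends continuously on $(\sigma,\eps)$. For some phase $\theta_0$ and some $\alpha=\alpha(\sigma,\eps)>0$,
\begin{equation}\label{eq:g}
 \log g=\mathrm{const}+2\alpha\cos(k\theta+\theta_0)+o(\alpha)\quad\text{in }C^2,\qquad\alpha\to0,
\end{equation}
as $\eps\to0$, uniformly in $\sigma$.
\end{proposition}
\begin{proof}
On bounded subsets of $\mathcal X\times\mathcal B$ we have $|\eps M|\le C\eps R^b$. Expansion of $G$ in \eqref{eq:N} shows that $\mathcal N$ is holomorphic in $(z,V)$, and that
\[
 \|\eps\mathcal N\|_{0,\varpi_1}+\|\langle\mathcal N\rangle-\mathcal Q(z,v)\|_{0,\varpi_2}\le C\eps R^b.
\]
For the second bound we use $\varpi\varpi_1=\varpi_2$ and the fact that terms linear in $z$ have mean zero. By Proposition~\ref{prop:linear} and the contraction principle,
\begin{equation}\label{eq:fluctuation}
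 \mathcal Lz=-\eps(\mathcal N-\langle\mathcal N\rangle),\qquad z_{\pm k}(0)=z_{*,\pm k}(0),
\end{equation}
has a unique solution $z[V]$ in a fixed large ball of $\mathcal X$. It is holomorphic in $V\in\mathcal B$, and its modes $|m|\ge2k$ have norm $O(\eps R^b)$.

Let $z^0[V]$ be the regular solution of modes $\pm k$ of $\mathcal Lz=0$ with $\eps=0$ and the same values at $\xi=0$. For $V\in\mathcal B$ the coefficients of \eqref{eq:first-order} are small, exponentially decaying perturbations of the starred ones. So $z^0$ is well defined and is $O(|r|^{0.41})$ at infinity, with three derivatives. With $\chi=(1+r^2/R)^{-1}$,
\[
 \|\mathcal L(\chi z^0)\|_{\mathcal Y}\le C(R^{-1/200}+\eps^2R^{1/2}).
\]
The first term comes from derivatives of $\chi$, and the second from the $\eps^2$ term in \eqref{eq:v}. Hence $\|z[V]-\chi z^0[V]\|_{\mathcal X}\to0$. It follows that the holomorphic maps $\mathcal F_\eps(V)=L_1V+\langle\mathcal N\rangle$ converge in $\|\cdot\|_{0,\varpi_2}$, uniformly on $\mathcal B$, to
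\[
 \mathcal F_0(V)=L_1V+\mathcal Q(z^0[V],f\nabla_\theta z^0[V]),\qquad \mathcal F_0(V_*)=0.
\]

We check that $\mathcal F_0'(V_*)$ is invertible. The radial part of $\mathcal F_0'(V_*)V'=F$ is the linearization of \eqref{eq:ode} and the Riccati equations, with source $-F^r/r$ in the equation for $s$. The normalization of $z^0$ adds the condition that $rD/f=[B,A]/f^2$ is unchanged at $\xi=0$. The linearized system has even power series solutions that are $O(r^{2k-4})$. There is no resonance at the exponent $2k-2$, because the coupling in the equation for $D$ is $O(r^{4k-6})$. These solutions are unique up to the one generated by translation in $\xi$. That solution changes $\log(rD/f)$ at $\xi=0$ by $2p(0)(1+O(1/k))-1-\nu(0)\ne0$, so the condition selects exactly one. By the eigenvalue bound in Proposition~\ref{prop:averaged}, it is $O(|r|^{2b-\beta})$ at infinity, which is the required bound on $V'^r/r$. The angular part is an equation $L_1V'^\theta=O(\varpi_2)$, solved uniquely from the origin.

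By Cauchy's estimate and the contraction principle, $\mathcal F_\eps$ has a unique zero $V_\eps$ in a fixed smaller ball, and $V_\eps\to V_*$. By uniqueness, $V_\eps$ and $z=z[V_\eps]$ are real on the real axis. Uniqueness and Montel's theorem give continuity in $(\sigma,\eps)$. Since $|\nabla Y-I|\le C\eps R^b$, the map $Y$ is a diffeomorphism of $\R^2$, and \eqref{eq:ansatz} solves \eqref{eq:profile}. Property (i) follows from $\omega>0$, $\nabla Y(0)=I$ and the rotational symmetry.

As $r\to\infty$, both $\dot z$ and $s-\sigma$ are $O(r^{2b-\beta})$. Thus $z$ has a limit, and \eqref{eq:rough-far} holds. Derivatives are controlled by holomorphy and the factor $e^{\eta|m|}$. Expanding \eqref{eq:ansatz} at infinity gives
\[
 \log g=\mathrm{const}+2\eps\Re\bigl(\Phi(+\infty)e^{ik\theta}\bigr)+O(\eps^2R^{2b})\quad\text{in }C^2,
\]
where $\Phi$ belongs to the mode $k$ of $z$. Put $\alpha=\eps|\Phi(+\infty)|\le C\eps R^b$, and apply \eqref{eq:lower-weight} to this mode. By \eqref{eq:fluctuation}, the source has norm $O(\eps R^{2b-b'})$. The left-hand side tends to infinity, because $z\to z_*$ locally and $|z_{*,k}|\ge r^{0.39}/C$. Hence $\alpha\ge\eps R^{b'}$ for small $\eps$. Since $\eps^2R^{2b}=o(\eps R^{b'})$, this proves \eqref{eq:g}.
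\end{proof}

\section{Commensurable exponents in the far field}\label{sec:far}

Regard $U$ as a complex function, so that $U(e^{2\pi i/k}y)=e^{2\pi i/k}U(y)$. At infinity, $|y|^2H^{-1}\dv(H\nabla\,\cdot\,)$ tends to
\[
 L_\infty=\partial_\xi^2+\sigma\partial_\xi+g^{-1}\partial_\theta(g\,\partial_\theta\,\cdot\,).
\]
On functions with this symmetry, $-g^{-1}\partial_\theta g\partial_\theta$ has eigenvalues $E_l=l^2(1+o(1))$, where $l=1,k-1,k+1,2k-1,\dots$. Let $\hat\nu_l$ be the positive root of $\nu^2+\sigma\nu=E_l$. By \eqref{eq:nu}, the only indicial roots of $L_\infty$ in $[-\sigma,1]$ are $\hat\nu_1,\hat\nu_{k-1},\hat\nu_{k+1}$, and they lie in $(0,\frac12)$.

\begin{lemma}\label{lem:resonance}
The parameters $\sigma$, $\eps$ and $c\ge10$ can be chosen so that $c(1-\hat\nu_l)$ is an integer for $l=1,k-1,k+1$.
\end{lemma}
\begin{proof}
Conjugation by $\sqrt g$ turns the angular operator into $-\partial_\theta^2+(\sqrt g)''/\sqrt g$. For $\log g=2\alpha\cos k\theta$, the potential is $-\alpha k^2\cos k\theta+\alpha^2k^2\sin^2k\theta$. The error in \eqref{eq:g} makes no first-order contribution, because its second derivative has mean zero. Second-order perturbation of the three simple eigenvalues gives
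\[
 E_l-l^2=\frac{\alpha^2k^2}2+\frac{\alpha^2k^4}4\sum_\pm\frac1{l^2-(l\pm k)^2}+o(\alpha^2)
 =\frac{2k^2l^2}{4l^2-k^2}\,\alpha^2+o(\alpha^2).
\]
Let $\mathbf e(\sigma,\eps)$ be the point of the projective plane with coordinates $(1-\hat\nu_l)_l$. In an affine chart,
\[
 \mathbf e(\sigma,\eps)=\mathbf e(\sigma,0)+\alpha^2(\mathbf n(\sigma)+o(1)).
\]
We have $\partial_\sigma\nu_l=-\nu_l/(2\nu_l+\sigma)$ and $\partial\hat\nu_l/\partial E_l=1/(2\hat\nu_l+\sigma)$. So $\mathbf n$ and $\partial_\sigma\mathbf e(\sigma,0)$ are independent if the matrix with rows
\[
 \Bigl((1-\nu_l)(2\nu_l+\sigma),\ \ \nu_l,\ \ \frac{l^2}{4l^2-k^2}\Bigr),\qquad l=1,k-1,k+1,
\]
is invertible. Its first row is $(\sigma+O(1),O(k^{-2}),O(k^{-2}))$. For $l=k\pm1$, the last entry is $\frac13(1\mp\frac2{3k})+O(k^{-2})$. By \eqref{eq:nu}, the determinant is
\[
 \sigma\Bigl(-\frac{32}{45k}+O(k^{-2})\Bigr)\ne0.
\]

Near a short arc of the curve $\mathbf e(\cdot,0)$, use the coordinates $(\sigma',h)\mapsto\mathbf e(\sigma',0)+h\mathbf n(\sigma')$. The map $(\sigma,\eps)\mapsto(\sigma',h)$ is continuous on a closed rectangle. It satisfies $\sigma'=\sigma+o(1)$, $h=0$ for $\eps=0$, and $h>0$ for small $\eps>0$. By the Poincar\'e--Miranda theorem its image contains an open set. Hence $\mathbf e$ takes a rational value at some $\eps>0$, and we clear denominators.
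\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Take the profile of Proposition~\ref{prop:exact} with the parameters of Lemma~\ref{lem:resonance}. With $\phi=\log(H/(|y|^\sigma g))$, the equations are
\[
 \dot\phi=-U\cdot\nabla\log H-\dv U,\qquad L_\infty U=-|y|^2\nabla\phi\cdot\nabla U.
\]
We use the following consequence of separation of variables and interior elliptic estimates \cite{Kondratiev}. If $W=O(r^{a_1})$ and $L_\infty W=O(r^{a_2})$ with all derivatives, where $a_2<a_1$ is not an indicial root, then $W$ is a finite sum of homogeneous solutions with exponents in $(a_2,a_1]$, plus $O(r^{a_2})$.

Suppose that $U$ is a finite sum of terms $r^{1-n/c}U_n(\theta)$ with exponents below $\frac12$, plus $O(r^{a_1})$. By \eqref{eq:rough-far}, this holds with $a_1=\frac9{10}$ and the empty sum. Integrating the first equation from infinity, and iterating, expands $\phi$ in powers $r^{-n/c}$ with exponents below $-\frac12$, up to $O(r^{a_1-1})$. The source in the second equation is then a sum of terms $r^{1-n/c}F_n(\theta)$ with negative exponents, plus $O(r^{a_1-1/10})$. Exponents in $[-\sigma,0)$ are not indicial, so each term has a particular solution of the same form. The homogeneous solutions also have this form, by Lemma~\ref{lem:resonance}. Thus $a_1$ may be lowered by at least $\frac1{20}$. After finitely many steps we obtain \eqref{eq:expansion}.
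\end{proof}

\section{Estimates for perturbations of the profile}\label{sec:linear}

From now on we use only Theorem~\ref{thm:profile}, and the other notation of Sections~\ref{sec:averaged}--\ref{sec:far} is released. Place the singular time at $t=0$. Put $\tau=-t$, $\kappa=1/c$ and $N=\lfloor2c\rfloor$. Define $d\asymp|x|+\tau^c$ by $|x|^2d^{-2}+\tau^2d^{-2\kappa}=1$. The functions
\[
 \bar\phi=c\sigma\log\tau+\log H(x/\tau^c),\qquad \bar u=c\tau^{c-1}U(x/\tau^c)
\]
satisfy $\bar\phi_t+\bar u\cdot\nabla\bar\phi+\dv\bar u=0$ and $L\bar u=0$, where $L=\Delta+\nabla\bar\phi\cdot\nabla$. The terms of \eqref{eq:expansion} contribute nonnegative integer powers of $\tau$, and the remainders carry a factor $\tau^{4c-1}$. Therefore
\begin{equation}\label{eq:background}
 |\partial_t^j\nabla^i(\bar\phi-\sigma\log d)|+d^{\kappa-1}|\partial_t^j\nabla^i\bar u|\le C_id^{-i-j\kappa}
 \qquad(i\ge0,\ 0\le j\le N+1).
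\end{equation}
This is where commensurability is used.

Write $\log\rho=\bar\phi+\psi$, $u=\bar u+v$ and $q=(\psi,v)$. We study
\begin{align}
 \psi_t+(\bar u+\iota v)\cdot\nabla\psi+v\cdot\nabla\bar\phi+\dv v&=F_1,\label{eq:psi}\\
 \iota v_t-Lv-\nabla\psi\cdot\nabla\bar u&=F_2,\label{eq:vel}
\end{align}
with $\iota\in\{0,1\}$. The system \eqref{eq:mass}--\eqref{eq:momentum} is the case
\begin{equation}\label{eq:true-source}
 \iota=1,\qquad F_1=0,\qquad
 F_2=\nabla\psi\cdot\nabla v-\bar u_t-u\cdot\nabla u-\gamma\rho^{\gamma-1}\nabla\log\rho .
\end{equation}
We call the case $\iota=0$, $F=0$ the \emph{limit system}.

On a set of points $(x,t)$, let $|h|_{i,a}=\sup d^{-a}\|h(x+d\,\cdot\,,t)\|_{C^{i+1/2}(B_{1/4})}$. For $0\le\delta\le\kappa$ and an integer $n\ge N+6$, define
\begin{align*}
 \|q\|&=\sum_{j\le N}\bigl(|\partial_t^j\psi|_{n-j,\,\delta-j\kappa}+|\partial_t^jv|_{n+1-j,\,1+\delta-(j+1)\kappa}\bigr),\\
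 \|F\|'&=\sum_{j\le N}\bigl(|\partial_t^jF_1|_{n-j,\,\delta-(j+1)\kappa}+|\partial_t^jF_2|_{n-1-j,\,\delta-1-(j+1)\kappa}\bigr),\\
 \|q\|_0&=\sup d^{-\delta}\bigl(|\psi|+d^{\kappa-1}|v|\bigr).
\end{align*}
The dilations $q_\lambda=(\lambda^{-\delta}\psi,\lambda^{\kappa-1-\delta}v)(\lambda x,\lambda^\kappa t)$ preserve the limit system and both norms of $q$.

\begin{lemma}\label{lem:apriori}
Fix $n$ sufficiently large. Let $q$ solve \eqref{eq:psi}--\eqref{eq:vel} in one of the following settings:
\begin{enumerate}
\item[(a)] $\iota=0$ and $\|q\|<\infty$ on $\R^2\times\{\tau>\tau_*\}$, with $\tau_*\ge0$;
\item[(b)] $\iota=1$, and $q$ is smooth with $\|q\|\le1$ on $\{|x|\le r_0,\ \tau_*\le\tau\le\tau_0\}$, where $\tau_*>0$, $\tau_0^c\le r_0$ and $r_0$ is small.
\end{enumerate}
Put $\mathfrak b=0$ in (a). In (b), let $\mathfrak b$ be the norm $\|q\|$ on the part of the region where $\tau=\tau_0$ or $|x|\ge r_0/2$. Then, with $C$ independent of $\delta,r_0,\tau_0,\tau_*$,
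\begin{equation}\label{eq:apriori}
 \|q\|\le C\bigl(\|q\|_0+\|F\|'+\mathfrak b\bigr).
\end{equation}
\end{lemma}
\begin{proof}
\emph{An adapted scale.} Let $\bar D=\partial_t+\bar u\cdot\nabla$. Modulo dilations, $\{\tau\ge0\}\setminus\{0\}$ is a closed disk. By Theorem~\ref{thm:profile}(i) and \eqref{eq:background}, $d^\kappa\bar D$ induces on it a $C^1$ vector field whose nonconstant orbits leave the center and cross the boundary transversally. Let $\chi\ge0$ vanish near the center and equal one outside a slightly larger neighborhood. Solve $d^\kappa\bar Dh=\chi$ with $h=0$ near the center. Then $h$ is $C^1$ on the closed disk. On the axis $x=0$ we have $\bar D\log d=-cd^{-\kappa}$, and the least eigenvalue $\lambda_{\min}$ of the symmetric part of $\nabla\bar u$ is positive. Hence $\mathsf d=de^{-Ah}\asymp d$ satisfies, for large $A$,
\begin{equation}\label{eq:adapted}
 \bar D\log\mathsf d-\lambda_{\min}\le-d^{-\kappa}.
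\end{equation}
In (b) we use this only with $\delta>0$ fixed and $r_0$ small in terms of $\delta$. Then \eqref{eq:adapted} holds for $\bar u+v$ with right-hand side $-\frac34d^{-\kappa}$.

\emph{Spatial derivatives.} For two points with $|x-x'|\le\eta d$, where $\eta=\eta(n)$ is small, put
\[
 \Xi=\mathsf d^{\,n+1/2}d^{-\delta}\,\frac{|\nabla^n\psi(x,t)-\nabla^n\psi(x',t)|}{|x-x'|^{1/2}}.
\]
Apply $\nabla^{n-1}$ to \eqref{eq:vel}. Use the interior Schauder estimate for $\iota\partial_t-\Delta$ in $L^\infty_tC^{1/2}_x$ \cite{Brandt}, on cylinders of radius comparable to $\eta d$, with initial data if they reach $\tau_0$. Its constant does not depend on the number of components, and $\mathsf d^n$ is nearly constant on these cylinders. So the analogous weighted quotient of $\nabla^n\dv v$ is at most $d^{-\kappa}(C_0\sup\Xi+C_n\mathfrak l)$, with $C_0$ independent of $n$. Here $\mathfrak l$ is $\|F\|'+\mathfrak b$ plus the weighted suprema of $\nabla^i\psi$, $i\le n$, and $\nabla^iv$, $i\le n+1$.

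Apply $\nabla^n$ to \eqref{eq:psi} and let $x,x'$ move with the transport field. By \eqref{eq:adapted},
\[
 d^\kappa\frac{d\Xi}{dt}\le-(n/2-C_0)\Xi+C_0\sup\Xi+C_n\mathfrak l .
\]
Follow the pair backward in time. Either it separates to distance $\eta d$ or reaches the set defining $\mathfrak b$, and there $\Xi\le C_n\mathfrak l$, or else $\int d^{-\kappa}\dd t$ diverges. For $n>6C_0$ we obtain $\sup\Xi\le C_n\mathfrak l$. Interpolation now bounds the terms with $j=0$ in $\|q\|$ by the right-hand side of \eqref{eq:apriori}.

\emph{Time derivatives.} Equation \eqref{eq:psi} controls $\partial_t^j\psi$ by the terms of $\|q\|$ with fewer time derivatives. The Schauder estimate for $\partial_t^j$ of \eqref{eq:vel} then controls $\partial_t^jv$, given its weighted supremum. For $j<N$, interpolation in time on intervals of length a small multiple of $d^\kappa$ bounds this supremum by
\begin{equation}\label{eq:interpolation}
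 \eta'\|q\|+C_{\eta'}(\|q\|_0+\|F\|'+\mathfrak b),\qquad \eta'>0\text{ arbitrary}.
\end{equation}
If the available past interval is too short, we use the initial value instead.

It remains to treat $\partial_t^Nv$. Its weight is $d^a$ with $a=1+\delta-(N+1)\kappa\in[-1.1,-0.9]$. By \eqref{eq:psi}, $(\iota\partial_t-L)\partial_t^Nv$ involves only $F$ and derivatives $\partial_t^j\nabla^iq$ with $j<N$ and $i\le2$. It is therefore at most $d^{a-2}$ times \eqref{eq:interpolation}. Choose a smooth positive radial function $\underline H$ with $\partial_r\log\underline H\le\partial_r\log H$, equal to a multiple of $r^{\sigma/2}$ for large $r$. Set
\[
 B(r)=\int_r^\infty\frac1{r'\underline H(r')}\int_0^{r'}\underline H(r'')(1+r''^2)^{a/2-1}r''\dd r''\dd r',
 \qquad \mathsf B=\tau^{ca}B(|x|/\tau^c).
\]
Then $B'\le0$ and $B=Cr^a(1+O(r^{-2}))$. Hence $\mathsf B\asymp d^a$, $-L\mathsf B\ge d^{a-2}/C$ and $|\mathsf B_t|\le Cd^{a-\kappa}$. So $\mathsf B$ is a barrier in both settings. The maximum principle bounds $\sup d^{-a}|\partial_t^Nv|$ by a multiple of \eqref{eq:interpolation}; in (a) we use that $\partial_t^Nv$ decays at infinity. Taking $\eta'$ small proves \eqref{eq:apriori}.
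\end{proof}

\begin{lemma}\label{lem:ancient}
For all but countably many $\delta\in(0,\kappa)$, the following hold. The limit system has no nonzero solution on $\{\tau>0\}$ with $\|q\|<\infty$. The space $\mathcal A$ of its solutions on $\{\tau>1\}$ with $\|q\|<\infty$ is finite dimensional. On the unit ball of $\mathcal A$, $d^{-\delta}(|\psi|+d^{\kappa-1}|v|)\to0$ uniformly as $d\to\infty$.
\end{lemma}
\begin{proof}
Consider complex pairs with $\psi$ homogeneous of degree $\mu$ and $v$ of degree $\mu+1-\kappa$, where $0<\Re\mu<\kappa$. After conjugation by $d^\mu$, the left-hand side of the limit system is a quadratic polynomial $\mathcal P(\mu)$ of bounded operators between fixed Banach spaces, the domain carrying the graph norm. Since the quotient disk is compact, \eqref{eq:apriori} with $\delta=\Re\mu$ shows that $\mathcal P(\mu)$ has closed range and finite-dimensional kernel. On the kernel, Euler's identity and \eqref{eq:apriori} give $|\Im\mu|\,\|q\|_0\le C\|q\|\le C\|q\|_0$. So the kernel is trivial for large $|\Im\mu|$. For such a semi-Fredholm family on a connected open set, the dimension of the kernel is constant outside a discrete set; this follows from \cite[Theorem~IV.5.31]{Kato} after writing the family as a linear pencil. Hence homogeneous solutions exist for only countably many $\mu$. Take $\delta$ different from their real parts.

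Suppose that $q\ne0$ is a solution on $\{\tau>0\}$ with finite norm. The bounded function $s\mapsto q_{e^s}$ has a point $\varrho$ in the support of its Fourier transform. Convolve it with an integrable function so as to obtain a nonzero solution with Fourier support within $1/j$ of $\varrho$. Normalize its norm $\|\cdot\|_0$ to one, and dilate it so that half of the supremum is attained on $d=1$. By \eqref{eq:apriori}, a subsequence converges as $j\to\infty$ to a nonzero solution. By Bernstein's inequality the limit is homogeneous of degree $\delta+i\varrho$, a contradiction.

If the decay assertion failed, dilation and compactness would again produce a nonzero solution on $\{\tau>0\}$. This decay, the Arzel\`a--Ascoli theorem and \eqref{eq:apriori} make the unit ball of $\mathcal A$ compact.
\end{proof}

\section{Formation of a dry point}\label{sec:main-proof}

At a fixed time, after scaling, $L$ is the operator $H^{-1}\dv(H\nabla\,\cdot\,)$ on $\R^2$. If $a$ is not one of its indicial roots at infinity, it is Fredholm from the H\"older space with weight $d^a$ to the one with weight $d^{a-2}$ \cite{Kondratiev,LM}. Its cokernel consists of solutions of $Lh=0$ with $h=O(|y|^{-\sigma-a})$. For $a>-\sigma$ these vanish by the maximum principle. So $L$ has a right inverse, which by interior estimates is bounded at every order of regularity.

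Fix $\delta$ as in Lemma~\ref{lem:ancient} such that none of the weights $1+\delta-(j+1)\kappa$, $0\le j<N$, is indicial. We use three small parameters: a mollification scale $\eta$, a radius $r_0$, and a time $\tau_0$ that is sufficiently small in terms of the other two. Below, $o(1)$ refers to this limit. For $\ba\in\mathcal A$, let $q^{\ba}=(\psi^{\ba},v^{\ba})$ be its dilate defined on $\{\tau>\tau_0\}$. By \eqref{eq:background}, as long as $\|q\|$ is bounded, the source \eqref{eq:true-source} satisfies
\begin{equation}\label{eq:small-source}
 \|F\|'\le C(r_0^\delta+r_0^{\kappa-\delta})\qquad\text{on }\{|x|\le4r_0,\ \tau\le\tau_0\}.
\end{equation}
Indeed, the pressure term is $O(d^{-1})$ for every $\gamma\ge1$, and the inertial terms are $O(d^{1-2\kappa})$.

\begin{lemma}\label{lem:data}
For $\|\ba\|\le1$ there are smooth data $(\log\rho,u)$ at $\tau=\tau_0$, supported in $|x|\le4r_0$ and continuous in $\ba$, with the following properties. Compute time derivatives from \eqref{eq:mass}--\eqref{eq:momentum}. Then $\|q\|\le C\|\ba\|+o(1)$ on $\{|x|\le r_0,\ \tau=\tau_0\}$. For $j<N$, the weighted supremum of $\partial_t^j(q-q^{\ba})$ on this set is $o(1)$. On $|x|\ge r_0/10$, all derivatives of the data are bounded independently of $\tau_0$ and $\ba$.
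\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff at scale $r_0$, equal to one on $|x|\le2r_0$ and supported in $|x|\le4r_0$. Let $\psi_0$ be the mollification of $\psi^{\ba}(\tau_0)$ at scale $\eta d$. We seek the time derivatives $v_0,\dots,v_{N-1}$ of $v$ at $\tau_0$, and set $v_N=0$. Define $\psi_1,\dots,\psi_N$ by differentiating \eqref{eq:psi}, with $F_1=0$ and $\chi$ in place of $\iota$. We require the time derivatives of orders $0,\dots,N-1$ of
\[
 Lv+\nabla\psi\cdot\nabla\bar u=\chi(v_t-F_2)
\]
to hold at $\tau_0$, with $F_2$ from \eqref{eq:true-source}. These equations have the form
\[
 Lv_j=\mathcal K_j(\psi_0,v_0,\dots,v_{j-1})+\mathcal E_j .
\]
The linear maps $\mathcal K_j$ are those of the limit system, and are bounded in the norms defining $\|q\|$ and $\|F\|'$. The terms $\mathcal E_j$ collect everything containing $\chi$. On bounded sets they are $o(1)$, together with their Lipschitz constants. This follows as in \eqref{eq:small-source}, since the term $\chi v_{j+1}$ gains a factor $r_0^{2-\kappa}$.

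The derivatives $v_j^{\ba}$ of $v^{\ba}$ solve these equations with $\psi_0=\psi^{\ba}(\tau_0)$ and $\mathcal E_j=0$. Apply the right inverses of $L$ to the equations for $v_j-v_j^{\ba}$, in triangular order. The contraction principle gives a solution of norm at most $C\|\ba\|+o(1)$, continuous in $\ba$. In the norms with one spatial derivative fewer, $\psi_0-\psi^{\ba}(\tau_0)=o(1)$. Hence so are all $v_j-v^{\ba}_j$ and $\psi_j-\psi_j^{\ba}$, $j<N$. Since $\psi_0$ is smooth, elliptic regularity, applied repeatedly in the order $v_0,\dots,v_{N-1}$, gives weighted bounds for all spatial derivatives, depending only on $\eta$. The data are $\log\rho=\chi(\bar\phi+\psi_0)$ and $u=\chi(\bar u+v_0)$.
\end{proof}

For the smooth positive solution with these data, write $E(\ba,\tau_*)$ for the sum of $\|\ba\|$ and the norm $\|q\|$ on $\{|x|\le r_0,\ \tau_*\le\tau\le\tau_0\}$.

\begin{lemma}\label{lem:exterior}
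If $E(\ba,\tau_*)\le1$, then $(\log\rho,u)$ is bounded in every $H^j(\{|x|\ge r_0/3\})$ for $\tau_*\le\tau\le\tau_0$, independently of $\ba$, $\tau_*$ and small $\tau_0$. Moreover $\mathfrak b\le C\|\ba\|+o(1)$.
\end{lemma}
\begin{proof}
Multiply $\phi=\log\rho$ and $u$ by a cutoff that vanishes for $|x|\le r_0/10$ and equals one for $|x|\ge r_0/5$. The product solves the system with a source supported in the annulus between these radii, where $E\le1$ bounds it in $H^4$. The local energy estimate gives the bound for $j=4$.

For $j>4$ argue by induction. Use a cutoff $\chi_j$ supported where the previous bounds hold, with its inner edge moving outward so fast that $\partial_t\chi_j+u\cdot\nabla\chi_j\le0$. Differentiate the equations $j$ times and integrate by parts once in the term $\nabla\phi\cdot\nabla u$. For $e_j=\int\chi_j^2(|\nabla^j\phi|^2+|\nabla^ju|^2)\dd x$ this gives
\[
 e_j'+\int\chi_j^2|\nabla^{j+1}u|^2\dd x\le C\Bigl(1+e_j+\int_{\operatorname{supp}\chi_j}|\nabla^ju|^2\dd x\Bigr).
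\]
The last integral is integrable in time by the previous step, which closes the induction. Thus all space and time derivatives are bounded on $|x|\ge r_0/3$, and each of them changes by $O(\tau_0)$ there. The bound on $\mathfrak b$ follows from Lemma~\ref{lem:data}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a linear map $\Pi$ with values in $\mathcal A$, given by integration against finitely many test functions compactly supported in $\{\tau>1\}$, whose restriction to $\mathcal A$ is the identity. Let $\mathcal O$ be the set of $(\ba,\tau_*)\in\mathcal A\times(0,\tau_0]$ such that the solution exists down to $\tau_*$ and $E(\ba,\tau_*)<1$. This set is relatively open. Extend $q$ by $q^{\ba}$ for $\tau>\tau_0$, and define the continuous map
\[
 \pi:\mathcal O\to\mathcal A,\qquad \pi(\ba,\tau_*)=\Pi\,q_{\tau_*^c}.
\]
The dilation sends the time $\tau_*$ to $1$. In particular $\pi(\ba,\tau_0)=\ba$, and $(0,\tau_0)\in\mathcal O$.

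We claim that, for a suitable choice of $\eta,r_0,\tau_0$, every zero of $\pi$ satisfies $E\le\frac12$. Otherwise there are zeros with $\frac12<E<1$ along a sequence of parameters tending to zero as above. By Lemmas~\ref{lem:apriori} and~\ref{lem:exterior} and \eqref{eq:small-source}, the extended functions satisfy $\|q\|_0\ge1/C$. Choose points at which half of this supremum is attained, and let $d_i$ be the values of $d$ there.

The ratios $d_i/\tau_0^c$ are bounded. Indeed, where $d\gg\tau_0^c$, the weighted size of $q^{\ba}$ is small by Lemma~\ref{lem:ancient}. The jump at $\tau_0$ is $o(1)$, and the subsequent weighted change is $O(\tau_0d^{-\kappa})$.

Dilate by $d_i$. The spatial domains exhaust $\R^2$. Along a subsequence the final times tend to some $\tau_\infty\in[0,1]$. The functions and their first $N-1$ time derivatives are locally equicontinuous up to the final time, apart from the jumps at $\tau_0$, which tend to zero by Lemma~\ref{lem:data}. They therefore converge to a nonzero function of finite norm on $\{\tau>\tau_\infty\}$. The limit solves the limit system, because $v_t$ acquires the factor $d_i^{2-\kappa}$, the term $v\cdot\nabla\psi$ acquires the factor $d_i^\delta$, and \eqref{eq:small-source} holds. If $\tau_\infty=0$, this contradicts Lemma~\ref{lem:ancient}. If $\tau_\infty>0$, a dilate of the limit is a nonzero element of $\mathcal A$ annihilated by $\Pi$, which is impossible. This proves the claim.

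Fix such parameters. By the claim, Lemma~\ref{lem:exterior} and the local theory, the zeros of $\pi$ with $\tau_*\ge\tau_1$ form a compact subset of $\mathcal O$ for each $\tau_1>0$. The Brouwer degree of $\pi(\cdot,\tau_*)$ at zero is therefore independent of $\tau_*$. It equals one at $\tau_*=\tau_0$. Hence there is a zero $\ba(\tau_*)$ for every $\tau_*\in(0,\tau_0]$. Take a limit point $\ba$ as $\tau_*\to0$. Its solution exists for all $0<\tau\le\tau_0$, with $\|q\|\le\frac12$ on $|x|\le r_0$.

Thus $|\psi|\le d^\delta$ and $|v|+d|\nabla v|\le Cd^{1+\delta-\kappa}$ near the origin, and Lemma~\ref{lem:exterior} controls the solution elsewhere. Together with \eqref{eq:background} and $\dv\bar u(0,t)=c\sigma/\tau$, this gives the bounds on $\rho$ and $u$, \eqref{eq:rates} and \eqref{eq:asymptotic}. Translating time so that the data are posed at $t=0$ gives the theorem with $T=\tau_0$.
\end{proof}

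\end{document}
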